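\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[A two-point comparison inequality]{A two-point comparison inequality and sharp symmetry thresholds for Liouville systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp two-point comparison inequality for logarithmic potentials. Like the sphere covering inequality, it turns a bound on the mass into symmetry. It needs no curvature bound, and it applies to systems with couplings of either sign. We obtain the exact uniqueness threshold $8\pi/3$ for the $SU(3)$ Toda system with equal masses on the round sphere, and the exact mass $4\pi$ up to which the mean field equation inherits the axial symmetry of every weight. We also characterize the nondegenerate weights for which $k$-fold symmetric solutions remain axially symmetric up to mass $8\pi k$.
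\end{abstract}

\maketitle

\section{Introduction}

Liouville systems
\begin{equation}\label{sys}
-\Delta u_i=\sum_{j=1}^N a_{ij}\rho_j\left(\frac{h_je^{u_j}}{\int_{S^2}h_je^{u_j}}-\frac1{4\pi}\right)\quad\text{on }S^2,\qquad 1\le i\le N,
\end{equation}
and their scalar case, the mean field equation
\begin{equation}\label{mf}
-\Delta u=\rho\left(\frac{he^{u}}{\int_{S^2}he^{u}}-\frac1{4\pi}\right)\quad\text{on }S^2,
\end{equation}
occur in conformal geometry, in Chern--Simons theory and in the statistical mechanics of vortices, see \cite{CK,CSW,GJM,JW,L}. Here $(a_{ij})$ is a real matrix and the masses $\rho_j,\rho$ are positive. The weights are continuous nonnegative functions of $x_3$, none identically zero. Solutions are bounded weak solutions, and so belong to $C^1(S^2)$. We call a solution \emph{axial} if it depends only on $x_3$, and \emph{$k$-symmetric} if it is invariant under the rotation by $2\pi/k$ about the $x_3$-axis. Every solution is $1$-symmetric.

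Much of what is known about symmetry for \eqref{mf} comes from the following result.

\begin{theorem}[Sphere covering inequality {\cite{GM}}]
Let $\Omega\subset\mathbb R^2$ be bounded and simply connected, and let $v_1,v_2\in C^2(\overline\Omega)$ satisfy $\Delta v_2+e^{2v_2}\ge\Delta v_1+e^{2v_1}\ge0$. If $v_2>v_1$ in $\Omega$ and $v_2=v_1$ on $\partial\Omega$, then $\int_\Omega(e^{2v_1}+e^{2v_2})\,dx\ge4\pi$.
\end{theorem}

For \eqref{mf} its curvature hypothesis becomes $\Delta\log h+\rho/4\pi\ge2$. Gui, Hang and Moradifam \cite{GHM} recast the inequality as a comparison theorem and found its dual. In their work and in \cite{BGJM} the curvature hypothesis may fail, but the conclusion then weakens, and it is empty when the excess curvature is large. The inequality also compares two solutions of a scalar equation, so it reaches only special systems \cite{GJM}. The method of moving planes requires monotone weights and cooperative couplings \cite{CK,CSW,L}.

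We prove symmetry theorems that have none of these restrictions. The first concerns constant weights.

\begin{theorem}\label{const}
Let $h_1=\dots=h_N=1$ and assume
\begin{equation}\label{row8}
\sum_{j=1}^N|a_{ij}|\rho_j\le8\pi,\qquad 1\le i\le N.
\end{equation}
Assume also that every row for which equality holds contains a negative entry. Then every solution of \eqref{sys} is constant.

In particular, let $(a_{ij})=\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$ and $\rho_1=\rho_2=\rho<4\pi$. Then all solutions of this $SU(3)$ Toda system are constant if and only if $\rho\le8\pi/3$.
\end{theorem}

For \eqref{mf} this is the known uniqueness for $\rho<8\pi$ (see \cite{CK,L}; larger masses are treated in \cite{GM,CGMZ}). The conformal factors of M\"obius maps show that the condition on the rows cannot be dropped. The second theorem allows arbitrary weights.

\begin{theorem}\label{axial}
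Let $k\ge1$ and assume
\begin{equation}\label{row4}
\sum_{j=1}^N|a_{ij}|\rho_j\le4\pi k,\qquad 1\le i\le N.
\end{equation}
Then, for all weights, every $k$-symmetric solution of \eqref{sys} is axial. Conversely, for every $\rho>4\pi k$ there is a smooth weight for which \eqref{mf} has a $k$-symmetric solution that is not axial.
\end{theorem}

For the scalar equation we can say exactly when this threshold doubles. Put
\[
H_k(x_3)=\frac{h(x_3)}{(1-x_3^2)^{k-1}}.
\]

\begin{theorem}\label{valley}
Let $k\ge1$ and let $h$ be positive.
\begin{enumerate}
\item Suppose that for some $c\in[-1,1]$ the function $H_k$ is nonincreasing on $(-1,c)$ and nondecreasing on $(c,1)$. If $\rho\le8\pi k$, then every $k$-symmetric solution of \eqref{mf} is axial, except in the case where $k=1$, $\rho=8\pi$ and $h$ is constant.
\item Suppose that $h$ is smooth and that $H_k'(c)=0$, $H_k''(c)\ne0$ for some $c\in(-1,1)$. For every sufficiently small $\delta$ with the sign of $H_k''(c)$, equation \eqref{mf} with $\rho=8\pi k(1+\delta)$ has a $k$-symmetric solution that is not axial.
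\end{enumerate}
Consequently, if $h$ is smooth and the critical points of $H_k$ in $(-1,1)$ are nondegenerate, then all $k$-symmetric solutions with $\rho\le8\pi k$ are axial if and only if $H_k$ has no local maximum in $(-1,1)$.
\end{theorem}

The weight $h=e^{-\gamma x_3}$, $\gamma\ge0$, describes the spherical Onsager vortex. Lin \cite{L} proved that its solutions are axial for $\rho<8\pi$, and conjectured the same for $\rho\le16\pi$. This was confirmed in \cite{GM} for $\gamma\le\rho/8\pi-1$, and a plane of symmetry was found in \cite{BGJM} for a larger bounded range of $\gamma$. For every $\gamma$, Theorem \ref{valley} gives the conjecture for solutions with a nontrivial rotational symmetry, and shows that $16\pi$ cannot be increased (Example \ref{ons}). We do not prove Lin's conjecture in full. Nor do we claim that \eqref{row8} is optimal for the Toda system with unequal masses.

Theorems \ref{const} and \ref{axial} rest on a comparison between the modulus of continuity of a density and that of its potential. For $\kappa>0$ let
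\[
\omega_\kappa(\ell)=2\arsinh\frac{\kappa\ell}2 .
\]

\begin{theorem}\label{comp}
Let $m$ be a positive continuous probability density on $S^2$, and let $-\Delta U=4\pi m-1$. If
\[
|\log m(x)-\log m(y)|\le2\omega_\kappa(|x-y|)\quad\text{for all }x,y\in S^2,
\]
then
\[
|U(x)-U(y)|\le\omega_\kappa(|x-y|)\quad\text{for all }x,y\in S^2 .
\]
\end{theorem}

The inequality is sharp: if $4\pi m$ is the area density of a conformal metric of curvature $1$, then $\log m-2U$ is constant. Its conclusion is two-sided, and this is why the signs of the $a_{ij}$ play no role. For Theorem \ref{axial} we apply the same inversions to the longitude alone. The resulting maps of $S^2$ are not conformal, but they preserve every axial weight, and the error they create has a favorable sign.

Several ideas are borrowed. The inversion identities are those of the integral form of the method of moving spheres \cite{CLO,Li}. Working with a well chosen modulus of continuity is familiar from other problems, for instance \cite{KNV}. Spheres adapted to a weight that first decreases and then increases appear in work of Chen and Li \cite{ChL} and Bianchi \cite{B} on prescribed curvature. Theorem \ref{valley}(1) combines them with the substitution $z\mapsto z^k$, which is standard for singular Liouville equations \cite{PT}. Theorem \ref{valley}(2) uses a reduction in the manner of Chang and Yang \cite{CY}; concentrating solutions in general, and the side of $8\pi k$ on which they lie, were studied by Chen and Lin \cite{CL}.

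Section \ref{sec2} contains the comparison inequality and the proofs of Theorems \ref{const} and \ref{axial}. Theorem \ref{valley} is proved in Section \ref{sec3}.

\section{Comparison of potentials without curvature bound}\label{sec2}

Fix $d\ge1$ and $\kappa>0$. For $P\in\mathbb R^{d+1}$ with $|P|^2=1+\kappa^{-2}$ and $\xi\in S^d$, set
\[
J(\xi)=\frac1{\kappa^2|\xi-P|^2},\qquad \sigma\xi=P+J(\xi)(\xi-P),\qquad D_P=\{\xi\in S^d:J(\xi)>1\}.
\]
Thus $\sigma\xi$ is the second point in which the line through $P$ and $\xi$ meets $S^d$. The map $\sigma=\sigma_P$ is a conformal involution with Jacobian $J^d$, and it exchanges the cap $D_P=\{\xi\cdot P>1\}$ with the complementary cap. Expanding the squares gives
\begin{align}
|\sigma\xi-\sigma\eta|^2&=J(\xi)J(\eta)|\xi-\eta|^2,\label{i1}\\
\frac{|\sigma\xi-\eta|^2}{J(\xi)}=\frac{|\xi-\sigma\eta|^2}{J(\eta)}&=|\xi-\eta|^2+\frac1{\kappa^2}\Big(1-\frac1{J(\xi)}\Big)\Big(1-\frac1{J(\eta)}\Big).\label{i2}
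\end{align}
On $D_P$ we have $\kappa|\xi-\sigma\xi|=J^{1/2}-J^{-1/2}$, that is,
\begin{equation}\label{i3}
\log J(\xi)=\omega_\kappa(|\xi-\sigma\xi|).
\end{equation}
Given $\xi\ne\xi'$, let $P(\xi,\xi')$ be the point with $|P|^2=1+\kappa^{-2}$ on the ray from $\xi'$ through $\xi$. For this $P$ we have $\xi\in D_P$ and $\sigma\xi=\xi'$. We also note that, by concavity,
\begin{equation}\label{conc}
\vartheta\,\omega_\kappa\le\omega_{\vartheta\kappa}\qquad(0<\vartheta<1).
\end{equation}

Let $(T,\nu)$ be a $\sigma$-finite measure space, let $b\ge0$ be measurable on $T\times T$, and let $m$ be a probability density on $T\times S^d$. Define
\begin{equation}\label{pot}
U(t,\xi)=-\int_T\int_{S^d}\log\big(b(t,s)+|\xi-\eta|^2\big)\,m(s,\eta)\,d\eta\,d\nu(s),
\end{equation}
and assume that the integral converges absolutely.

\begin{lemma}\label{key}
Suppose $m(s,\eta)\le e^{d\,\omega_\kappa(|\eta-\eta'|)}m(s,\eta')$ for all $s,\eta,\eta'$. Then for $\xi\in D_P$
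\begin{equation}\label{keyineq}
U(t,\xi)-U(t,\sigma\xi)\le(1-\varepsilon)\,\omega_\kappa(|\xi-\sigma\xi|),
\end{equation}
where
\begin{equation}\label{e1}
\varepsilon=\int_T\int_{D_P}\frac{b(t,s)}{b(t,s)+4}\,m(s,\eta)\,d\eta\,d\nu(s).
\end{equation}
If $T$ is a point of mass one and $b=0$, then \eqref{keyineq} also holds with
\begin{equation}\label{e2}
\varepsilon=c_\kappa\int_{D_P}\big(J^d\,m\circ\sigma-m\big)\log J\,d\eta,
\end{equation}
where $c_\kappa>0$ depends only on $\kappa$, and the integrand is nonnegative.
\end{lemma}

\begin{proof}
Let $m^*(s,\eta)=J(\eta)^dm(s,\sigma\eta)$. By \eqref{i3} and the hypothesis, $m^*\ge m$ on $T\times D_P$. The integral of $m+m^*$ over this set is $1$. For $\eta\in D_P$, $\eta\ne\xi$, write
\[
\alpha=\log J(\xi),\quad\beta=\log J(\eta),\quad e^p=|\xi-\eta|^2,\quad e^q=\frac{|\sigma\xi-\eta|^2}{J(\xi)} .
\]
Then $\alpha,\beta>0$, and $p<q$ by \eqref{i2}. The function $g(r)=-\log(b(t,s)+e^r)$ is concave, with $-1\le g'<0$. We substitute $\sigma\eta$ for $\eta$ outside $D_P$ and use \eqref{i1} and \eqref{i2} to obtain
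\begin{equation}\label{split}
U(t,\sigma\xi)-U(t,\xi)+\alpha=\int_T\int_{D_P}(A\,m^*+B\,m)\,d\eta\,d\nu,
\end{equation}
where
\[
A=\alpha+g(p+\alpha+\beta)-g(q+\beta),\qquad B=\alpha+g(q+\alpha)-g(p).
\]
Using first $g'\ge-1$ and then concavity, we get
\[
A\ge g(p+\beta)-g(q+\beta)\ge g(p)-g(q)\ge0 .
\]
Hence $Am^*+Bm\ge(A+B)m$. Since $e^{q+\alpha}=|\sigma\xi-\eta|^2\le4$,
\[
A+B\ge\alpha+g(q+\alpha)-g(q)=\int_q^{q+\alpha}\frac{b}{b+e^r}\,dr\ge\frac{b}{b+4}\,\alpha .
\]
In view of \eqref{i3}, this proves \eqref{keyineq} with \eqref{e1}.

If $b=0$, then $A=-B=q-p$. By \eqref{i2},
\[
q-p\ge\log\Big(1+\frac{(1-e^{-\alpha})(1-e^{-\beta})}{4\kappa^2}\Big)\ge c_\kappa\,\alpha\beta,
\]
because $\alpha$ and $\beta$ are bounded in terms of $\kappa$. Inserting this in \eqref{split} gives \eqref{keyineq} with \eqref{e2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Up to a constant, $U(x)=-\int\log|x-y|^2\,m(y)\,dy$. Apply Lemma \ref{key} with $d=2$ and $b=0$, once for $P(x,y)$ and once for $P(y,x)$.
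\end{proof}

\begin{proof}[Proof of Theorem \ref{const}]
Let $m_j=e^{u_j}/\int e^{u_j}$ and $U_j(x)=-\int\log|x-y|^2\,m_j(y)\,dy$. Then
\[
u_i=\frac1{4\pi}\sum_ja_{ij}\rho_jU_j+\text{const}.
\]
Since $u_i\in C^1$, the number
\[
\kappa=\max_i\,\sup_{x\ne y}\frac{2\sinh\big(|u_i(x)-u_i(y)|/4\big)}{|x-y|}
\]
is finite. Assume $\kappa>0$. It is the least number such that
\begin{equation}\label{least}
|u_i(x)-u_i(y)|\le2\omega_\kappa(|x-y|)\quad\text{for all }i,x,y.
\end{equation}
So Lemma \ref{key} applies to each $m_j$, with $d=2$. Let $\varepsilon_j(P)\ge0$ be the corresponding quantity \eqref{e2}. It is continuous on the sphere $|P|^2=1+\kappa^{-2}$. If $\varepsilon_j(P)=0$, then
\begin{equation}\label{inv}
u_j(x)-u_j(\sigma_Px)=2\omega_\kappa(|x-\sigma_Px|)\quad\text{for all }x\in D_P.
\end{equation}
Let $x\ne y$. We use the lemma with $P=P(x,y)$ for the positive entries of the matrix, and with $P'=P(y,x)$ for the negative ones. This yields
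\begin{equation}\label{star}
\frac{4\pi\,(u_i(x)-u_i(y))}{\omega_\kappa(|x-y|)}\le\sum_{a_{ij}>0}a_{ij}\rho_j\big(1-\varepsilon_j(P)\big)+\sum_{a_{ij}<0}|a_{ij}|\rho_j\big(1-\varepsilon_j(P')\big).
\end{equation}

Suppose first that no $\varepsilon_j$ has a zero. By compactness and \eqref{row8}, the right side of \eqref{star} is at most $8\pi\vartheta$ for a fixed $\vartheta\in(0,1)$. By \eqref{conc}, inequality \eqref{least} then holds with $\vartheta\kappa$ in place of $\kappa$, which is impossible.

Hence $\varepsilon_i(P)=0$ for some $i$ and $P$. By \eqref{inv}, the left side of \eqref{star} equals $8\pi$ whenever $x\in D_P$ and $y=\sigma_Px$. So equality holds in row $i$ of \eqref{row8}, and by assumption $a_{il}<0$ for some $l$. Moreover
\[
\varepsilon_l(P')=0\quad\text{for }P'=P(\sigma_Px,x),\ x\in D_P .
\]
Write \eqref{inv} for $u_l$ and such a $P'$, divide by the distance between the two points, and let them tend to $z\in\partial D_{P'}$. We find that the derivative of $u_l$ at $z$ along the unit vector $\kappa(P'-z)$ is $2\kappa$. Since $|\nabla u_l|\le2\kappa$ by \eqref{least},
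\begin{equation}\label{grad}
\nabla u_l(z)=2\kappa^2(P'-z)\quad\text{on }\partial D_{P'}.
\end{equation}
Now $P'$ is the second point in which the line through $P$ and $x$ meets the sphere of radius $|P|$. It therefore depends continuously and injectively on $x\in D_P$. Two distinct nearby choices of $P'$ give congruent circles $\partial D_{P'}$ which intersect, and \eqref{grad} is contradictory at a common point. Thus $\kappa=0$, and every $u_i$ is constant.

For the Toda system, \eqref{row8} reads $3\rho\le8\pi$, and both rows have a negative entry. Example \ref{toda} below supplies the converse.
\end{proof}

From now on we use the coordinates
\[
x=\Big(\frac{\cos\theta}{\cosh t},\frac{\sin\theta}{\cosh t},\tanh t\Big),\qquad z=e^{t+i\theta},
\]
in which the round metric is $(dt^2+d\theta^2)/\cosh^2t$ and
\begin{equation}\label{chord}
|x-x'|^2=\frac{2\cosh(t-t')-2\cos(\theta-\theta')}{\cosh t\,\cosh t'}.
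\end{equation}
We have
\[
\prod_{l=1}^k\Big(2\cosh\tau-2\cos\big(\theta+\tfrac{2\pi l}k\big)\Big)=2\cosh k\tau-2\cos k\theta .
\]
Hence, if $\mu$ is a $k$-symmetric probability measure with bounded density,
\begin{multline}\label{green}
-\int\log|x-x'|^2\,d\mu(x')=\log\cosh t+\text{const}\\-\frac1k\int\log\big(2\cosh k(t-t')-2\cos k(\theta-\theta')\big)\,d\mu(x').
\end{multline}
We write $\pi_k$ for the map $z\mapsto z^k$ of $S^2$.

\begin{proof}[Proof of Theorem \ref{axial}]
Regard the $u_j$ as functions of $t\in T=\mathbb R$ and $\xi=e^{ik\theta}\in S^1$. Let $m_j$ be the probability density on $\mathbb R\times S^1$ proportional to $h_je^{u_j}/\cosh^2t$. Define $U_j$ by \eqref{pot} with $b(t,s)=2\cosh k(t-s)-2$. By \eqref{green},
\[
u_i(t,\xi)=u_i^0(t)+\frac1{4\pi k}\sum_ja_{ij}\rho_jU_j(t,\xi)
\]
for some functions $u_i^0$ of $t$ alone. Assume the solution is not axial. Since $\partial_\theta u_i$ is bounded, there is a least $\kappa>0$ such that
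\[
|u_i(t,\xi)-u_i(t,\xi')|\le\omega_\kappa(|\xi-\xi'|)\quad\text{for all }i,t,\xi,\xi'.
\]
The weights do not depend on $\xi$, so Lemma \ref{key} applies to each $m_j$, with $d=1$. The $u_j$ are bounded and the length of $D_P$ depends only on $\kappa$. Hence the quantity \eqref{e1} is at least
\[
c\int_{\mathbb R}\tanh^2\frac{k(t-s)}2\ \frac{h_j(\tanh s)}{\cosh^2s}\,ds
\]
with $c>0$ independent of $t$ and $P$. This is a positive continuous function of $t$ with positive limits at $\pm\infty$. So there is $\vartheta\in(0,1)$ such that
\[
|U_j(t,\xi)-U_j(t,\xi')|\le\vartheta\,\omega_\kappa(|\xi-\xi'|)\quad\text{for all }j,t,\xi,\xi'.
\]
By \eqref{row4} and \eqref{conc} we may replace $\kappa$ by $\vartheta\kappa$, a contradiction. The converse is Example \ref{band}.
\end{proof}

\begin{remark}
This proof uses the exponential only through the inequality $f(x_3,p)\le e^{|p-q|}f(x_3,q)$. It therefore applies to $-\Delta u=f(x_3,u)-g(x_3)$ whenever $f,f_u,g$ are continuous and $|f_u|\le f$: a solution with $\int_{S^2}f(x_3,u)\le4\pi$ is axial. No monotonicity of $f$ is needed.
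\end{remark}

\begin{example}\label{toda}
Let $(a^{ij})$ be the inverse of the $SU(3)$ Cartan matrix. On pairs of $H^1$ functions with mean zero, consider
\[
I_\rho(u)=\frac12\sum_{i,j}a^{ij}\int\nabla u_i\cdot\nabla u_j-\rho\sum_i\log\int e^{u_i}.
\]
Jost and Wang \cite{JW} proved that $I_{4\pi}$ is bounded below. So for $\rho<4\pi$ the functional $I_\rho$ is coercive, and it has a minimizer, which solves the Toda system. The second variation at $0$ in the direction $(x_3,-x_3)$ is
\[
2\Big(\frac23-\frac\rho{4\pi}\Big)\int x_3^2 .
\]
It is negative for $\rho>8\pi/3$, and then the minimizer is not constant.
\end{example}

\begin{example}\label{band}
Let $\rho>4\pi k$. If $\rho=8\pi k$, then
\[
h=(1-x_3^2)^{k-1},\qquad u=2k\log(1+|z|^2)-2\log(1+|z^k-1|^2)
\]
give a $k$-symmetric solution of \eqref{mf} that is not axial.

Otherwise there is a multiple $n$ of $k$ with $4\pi n<\rho<8\pi n$. Choose $\tau>0$ with $\rho e^{-2n\tau}>4\pi n$, and a smooth weight $h$ supported in $\{|t|\le\tau\}$. On $n$-symmetric $H^1$ functions with mean zero, consider
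\[
I(u)=\frac12\int|\nabla u|^2-\rho\log\int he^u .
\]
Write $u=v\circ\pi_n$. Then $\int|\nabla u|^2=n\int|\nabla v|^2$ and $\int he^u\le C\int e^v$. The mean of $v$ is a mean of $u$ with a bounded weight, so it is at most $C\|\nabla u\|_2$. Moser's inequality \cite{M} states that $\log\int e^{v-\bar v}\le\frac1{16\pi}\int|\nabla v|^2+C$, where $\bar v$ is the mean of $v$. It gives
\[
I(u)\ge\Big(\frac12-\frac\rho{16\pi n}\Big)\|\nabla u\|_2^2-C\|\nabla u\|_2-C .
\]
Thus $I$ has a minimizer, and by symmetric criticality it solves \eqref{mf}. If it were axial, its second variation in the direction $e^{-n|t|}\cos n\theta$ would be at most $2\pi n-\frac\rho2e^{-2n\tau}$, which is negative.
\end{example}

\section{Mean field equation with mass up to $8\pi k$}\label{sec3}

We now use inversions of the quotient sphere $\pi_k(S^2)$, with their centers kept at the height where the weight is smallest.

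\begin{proof}[Proof of Theorem \ref{valley}(1)]
Let $u$ be a $k$-symmetric solution and $\lambda=\rho/4\pi k\le2$. Let $m$ be the density of the image of $he^u/\int he^u$ under $\pi_k$. In this proof $x$ denotes a point of the quotient sphere, so that $x_3=\tanh kt$. Put
\[
H(x_3)=H_k(\tanh t),\qquad W=\frac{(2\cosh t)^k}{\cosh kt}=\big((1+x_3)^{1/k}+(1-x_3)^{1/k}\big)^k .
\]
There is $s\in[-1,1]$ such that $H$ is nonincreasing to the left of $s$ and nondecreasing to the right of $s$. The density $m$ is proportional to $he^u\cosh^2kt/\cosh^2t$, that is, to $HW^{-2}e^u$. It is continuous away from the poles, and it grows at most like $\operatorname{dist}^{-2+2/k}$ near them. So $m\in L^q$ for some $q>1$. By \eqref{green} and \eqref{chord},
\begin{equation}\label{meq}
\log m=\log H-(2-\lambda)\log W-\lambda\int\log|x-y|^2\,m(y)\,dy+\text{const}.
\end{equation}

Fix a unit vector $e\in\mathbb R^2$. For $R>R_0=\sqrt{1-s^2}$, let $\sigma$, $J$ and $D$ be as in Section \ref{sec2} with $P=(Re,s)$. On $D$, except at the images of the poles, define
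\[
\Psi=\log\frac{J^2\,m\circ\sigma}{m},\qquad G(x,y)=\log\frac{|\sigma x-y|^2}{J(x)|x-y|^2}.
\]
By \eqref{i2}, $0<G(x,y)\le\log(4/|x-y|^2)$ for $x,y\in D$. From \eqref{meq}, \eqref{i1} and \eqref{i2} we get
\begin{equation}\label{psi}
\Psi=\log\frac{H\circ\sigma}H+(2-\lambda)\log\frac{JW}{W\circ\sigma}+\lambda\int_DG(\cdot,y)\big(e^{\Psi(y)}-1\big)m(y)\,dy .
\end{equation}
The choice of $P$ gives
\begin{equation}\label{height}
(\sigma x)_3-s=J(x)(x_3-s).
\end{equation}
So the first term on the right of \eqref{psi} is nonnegative on $D$. By \eqref{height} also
\[
1\pm(\sigma x)_3=J(1\pm x_3)-(J-1)(1\pm s).
\]
Since $W$ is strictly increasing and homogeneous of degree one in $(1+x_3,1-x_3)$, we have $W\circ\sigma<JW$ on $D$. Hence the second term is nonnegative too. We draw two conclusions.

(a) \emph{There is $\varepsilon_0>0$, independent of $R$, such that $|\{\Psi<0\}|<\varepsilon_0$ implies $\Psi\ge0$.} Indeed, \eqref{psi} shows that the negative part $\Psi^-$ is bounded and that
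\[
\sup\Psi^-\le2\sup\Psi^-\cdot\sup_x\int_{\{\Psi<0\}}\log\frac4{|x-y|^2}\,m(y)\,dy .
\]
By H\"older's inequality, the last integral is less than $1/4$ if the set is small enough.

(b) \emph{If $\Psi\ge0$, then $\Psi>0$.} Otherwise \eqref{psi} forces $\Psi\equiv0$, $\lambda=2$ and $H\circ\sigma\equiv H$. Take $y$ with $y_3\ne s$, outside the plane spanned by $P$ and the $x_3$-axis. Then $x=\sigma y$ has the same two properties, and $\partial_\theta J(x)\ne0$. By \eqref{height}, the heights of the image under $\sigma$ of the latitude circle through $x$ fill a neighborhood of $y_3$, and $H$ is constant there. Thus $H$ is locally constant on $(-1,1)\setminus\{s\}$, and so it is constant. As $h$ is positive, this means that $k=1$, $h$ is constant and $\rho=8\pi$, which was excluded.

As $R\downarrow R_0$ the area of $D$ tends to zero. So by (a), $\Psi\ge0$ for $R$ near $R_0$. The set of $R$ for which $\Psi\ge0$ is closed. It is also open: at such an $R$ we have $\Psi>0$ by (b), so for nearby values the set $\{\Psi<0\}$ has small measure, and (a) applies. Hence $\Psi\ge0$ for all $R>R_0$.

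As $R\to\infty$, $J$ tends to $1$ and $\sigma$ tends to the reflection $\sigma_\infty$ in the plane orthogonal to $(e,0)$. So $m\circ\sigma_\infty\ge m$ on the hemisphere centered at $(e,0)$. Replacing $e$ by $-e$ gives equality. Since $e$ is arbitrary, $m$ is axial, and so is $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{valley}(2)]
View $H_k$ as a radial function $\mathcal H$ of $\zeta=z^k\in\mathbb C\setminus\{0\}$. It is smooth, and $\mathcal H\le C(|\zeta|+|\zeta|^{-1})^{2-2/k}$. Choose a short interval $[a_1,a_2]\subset(0,\infty)$ around the critical radius, such that $\mathcal H'(a_1)\mathcal H'(a_2)<0$ and $\Delta\mathcal H$ has the sign of $\delta$ on it.

Let $y\in\mathbb C$ be the stereographic coordinate on an auxiliary unit sphere. Denote averages over this sphere by $\langle\cdot\rangle$, and put
\[
Y_1=\frac{2\operatorname{Re}y}{1+|y|^2},\qquad Y_3=\frac{|y|^2-1}{|y|^2+1}.
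\]
For $a\in[a_1,a_2]$ and small $\epsilon>0$ define
\[
V_0=\frac{\mathcal H(a+\epsilon y)}{\mathcal H(a)},\qquad Q=\frac{(1+|a+\epsilon y|^{2/k})^k}{(1+a^{2/k})^k\,(1+|y|^2)},\qquad V=V_0\,Q^{2\delta}.
\]
Suppose that $v$ is a bounded solution of
\begin{equation}\label{aux}
\Delta v+2(1+\delta)(Ve^v-1)=0
\end{equation}
on the auxiliary sphere. Then
\begin{equation}\label{back}
u=v(y)+2(1+\delta)\log Q(y),\qquad y=\frac{z^k-a}\epsilon,
\end{equation}
is bounded and $k$-symmetric. A direct computation gives $\Delta u=2k(1+\delta)-Che^u$ away from the poles, with a constant $C>0$. The singularities at the poles are removable, and integration over $S^2$ identifies $C$. So $u$ solves \eqref{mf} with $\rho=8\pi k(1+\delta)$.

It remains to solve \eqref{aux}. Choose $0<\tau_1<\tau_2$ such that
\[
\tau_1\frac{|\Delta\mathcal H(a)|}{2\mathcal H(a)}<1<\tau_2\frac{|\Delta\mathcal H(a)|}{2\mathcal H(a)}\quad\text{on }[a_1,a_2].
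\]
For $\tau\in[\tau_1,\tau_2]$, let $\epsilon$ be the small solution of $\epsilon^2\log(1/\epsilon)=\tau|\delta|$. Then $\epsilon^2=o(\delta)$ and $\delta=o(\epsilon)$ as $\delta\to0$. The estimates below are uniform in $(a,\tau)$.

Fix $1<q<q_1<2$ with $q_1(k-1)<k$. On $\{|y|\ge a/2\epsilon\}$ the normalized area measure is at most $\epsilon^2|\zeta-a|^{-4}\,d\zeta$, where $\zeta=a+\epsilon y$. So the integral of $1+V_0^{q_1}$ over this set is $O(\epsilon^2)$. On the complement we use Taylor's formula. We obtain $\|V_0-1\|_{q_1}=O(\epsilon)$ and
\[
\langle V_0Y_1\rangle=\frac{\mathcal H'(a)}{2\mathcal H(a)}\,\epsilon+o(\epsilon),\qquad
\langle V_0Y_3\rangle=\frac{\Delta\mathcal H(a)}{2\mathcal H(a)}\,\epsilon^2\log\frac1\epsilon+O(\epsilon^2).
\]
Next, $|\log Q|\le C+C\log(1+|y|^2)$, and $Q\to(1-Y_3)/2$ pointwise. Hence $(Q^{2\delta}-1)/2\delta$ converges to $\log\frac{1-Y_3}2$ in every $L^p$ with $p<\infty$. Since $\langle Y_3\log(1-Y_3)\rangle=-1/2$, H\"older's inequality gives $\|V-1\|_q=O(\epsilon)$ and
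\begin{equation}\label{mom}
\langle VY_1\rangle=\epsilon\Big(\frac{\mathcal H'(a)}{2\mathcal H(a)}+o(1)\Big),\qquad
\langle VY_3\rangle=\delta\Big(\tau\frac{|\Delta\mathcal H(a)|}{2\mathcal H(a)}-1+o(1)\Big).
\end{equation}
Moreover $V$ depends continuously on $(a,\tau)$ in $L^q$, because it does so almost everywhere and is bounded in $L^{q'}$ for $q<q'<q_1$.

We work with functions that are even under $y\mapsto\bar y$, as $V$ is. Among them the kernel of $\Delta+2$ is spanned by $Y_1$ and $Y_3$. Recall that $W^{2,q}\subset C^0$. The implicit function theorem gives $v\perp Y_1,Y_3$ and numbers $\Lambda_1,\Lambda_3$, depending smoothly on $(V,\delta)\in L^q\times\mathbb R$ near $(1,0)$, such that
\[
\Delta v+2(1+\delta)(Ve^v-1)=\Lambda_1Y_1+\Lambda_3Y_3 .
\]
They vanish when $V=1$, so $\|v\|_{W^{2,q}}=O(\epsilon)$. Multiplying by $Y_i$ and averaging, we find
\[
\Lambda_i=6(1+\delta)\langle VY_i\rangle+O(\epsilon^2),\qquad i=1,3.
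\]
By \eqref{mom}, for small $\delta$ the function $\Lambda_1$ has opposite signs on the sides $a=a_1$ and $a=a_2$ of the rectangle $[a_1,a_2]\times[\tau_1,\tau_2]$. Likewise $\Lambda_3$ has opposite signs on the sides $\tau=\tau_1$ and $\tau=\tau_2$. By the Poincar\'e--Miranda theorem they have a common zero, and there $v$ solves \eqref{aux}.

Finally, the function \eqref{back} tends to $0$ where $z^k=a$, and to $-\infty$ where $z^k=-a$. So it is not axial for small $\delta$.
\end{proof}

The last statement of Theorem \ref{valley} follows. If $H_k$ has only nondegenerate critical points and no local maximum, it has at most one critical point and is not constant, so (1) applies. If it has a local maximum, (2) applies with $\delta<0$.

\begin{example}\label{ons}
Let $h$ be smooth and positive, with $\log h$ convex in $x_3$. The Onsager weight $e^{-\gamma x_3}$ is of this kind for every $\gamma$. For $k\ge2$ the function $\log H_k=\log h-(k-1)\log(1-x_3^2)$ has positive second derivative and tends to $+\infty$ at $\pm1$. So both parts of Theorem \ref{valley} apply. All $k$-symmetric solutions are axial for $\rho\le8\pi k$, and this fails for every $\rho$ slightly larger than $8\pi k$.

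The rotations about the $x_3$-axis that preserve a solution form either the whole circle or a finite cyclic group. Hence a solution with $\rho\le16\pi$ that is invariant under one nontrivial rotation about this axis is axial, and the number $16\pi$ is optimal for every $\gamma$.
\end{example}

\end{document}
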